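\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{question}{Question}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\oC}{\overline C}

\begin{document}

\title{Exotic smoothings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smoothings of arbitrary closed orientable manifolds. Call a smoothing essential if its normal invariant is nonzero, so that its marking is not homotopic to a diffeomorphism. We prove that every arithmetic progression contains a progression of dimensions in which a single exotic sphere gives an essential smoothing of \emph{every} closed oriented manifold. In particular, every closed orientable hyperbolic manifold of such a dimension has an exotic smooth structure, with no need to pass to a cover.

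We also construct essential smoothings of every smooth projective variety of large dimension $N$ and degree less than $\exp(N^{1/3}/8)$, and, for a set of $N$ of density one, of every closed symplectic $2N$-manifold with torsion-free homology.

The proofs detect stable cohomotopy classes in modules over the Brown--Peterson spectrum, by means of an unstable operation defined at every chromatic height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study smoothings of a closed connected smooth manifold $M$ of dimension at least five. A \emph{marked smoothing} is a homeomorphism $h\colon M'\to M$ from a smooth manifold. We call it \emph{essential} if its normal invariant in $[M,G/O]$ is nonzero. In that case $h$ is not homotopic to a diffeomorphism. The normal invariants of all marked smoothings form a finite abelian group $\oC(M)$.

\begin{question}
In which dimensions does every closed orientable manifold have an essential smoothing?
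\end{question}

Most earlier work treats one family of manifolds at a time. For complex projective spaces, exotic smooth structures were found in various dimensions by Farrell--Jones \cite{FJ94}, Kasilingam \cite{Kas}, Bauer--Quigley \cite{BQ} and Basu--Biswas \cite{BB}. Hou--Kong--Xu \cite{HKX} conjectured that they exist on $\CP^N$ for all $N\geq4$, and proved this for a set of $N$ of density one. For hyperbolic manifolds, the constructions of \cite{FJ89,FJ94,BB} work on a suitable finite cover. The $\alpha$-invariant \cite{Hit} applies uniformly to a large class of manifolds, but only to spin manifolds and only in dimensions $1$ and $2$ modulo $8$.

Our first result places no condition on the manifold beyond orientability.

\begin{thmx}\label{thm:all}
Let $p$ be an odd prime. Every infinite arithmetic progression contains an infinite arithmetic progression $\mathcal P$ with the following property. For each $n\in\mathcal P$ there is a homotopy sphere $\Sigma\in\Theta_n$ of $p$-power order such that $M\mathbin\#\Sigma$ is an essential smoothing of $M$ for every closed oriented $n$-manifold $M$.
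\end{thmx}

Thus $\Sigma$ lies in the homotopy inertia group of no oriented manifold. The theorem can be iterated, and it gives long runs of consecutive dimensions.

\begin{corx}\label{cor:runs}
For all $r$ and $L$ there is an infinite arithmetic progression of integers $n$ such that $|\oC(M)|\geq r$ for every closed orientable manifold $M$ with $n\leq\dim M\leq n+L$. In these dimensions, for $r\geq2$, every closed orientable real, complex or quaternionic hyperbolic manifold is homeomorphic to a smooth manifold not diffeomorphic to it.
\end{corx}

The next two results extend the conjecture and the density theorem of Hou--Kong--Xu from $\CP^N$ to large classes of manifolds.

\begin{thmx}\label{thm:projective}
Let $N$ be sufficiently large. A closed oriented $2N$-manifold $M$ has an essential smoothing if either
\begin{enumerate}
\item[(i)] some $x\in H^2(M;\Z)$ satisfies $0<|\langle x^N,[M]\rangle|<\exp(N^{1/3}/8)$, or
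\item[(ii)] $M$ is a complex Grassmannian.
\end{enumerate}
\end{thmx}

Part (i) applies to every smooth projective variety of degree below the stated bound, whatever its fundamental group or torsion. Degree one gives the conjecture of \cite{HKX} for large $N$. Part (ii) comes from a criterion on Betti numbers, Theorem~\ref{thm:betti}.

\begin{thmx}\label{thm:symplectic}
For every $r$ there is a set of integers $N$ of natural density one such that $|\oC(M)|\geq r$ for every closed symplectic $2N$-manifold $M$ with torsion-free homology.
\end{thmx}

\begin{rmk}
We state the limits of these results. An essential smoothing need not change the diffeomorphism type, and Theorem~\ref{thm:all} cannot be improved in this respect: Winkelnkemper \cite{Win} constructed manifolds $M$ with $M\mathbin\#\Sigma\cong M$ for all $\Sigma$; see also Kreck \cite{Kre}. We obtain new diffeomorphism types only when every self-equivalence of $M$ is homotopic to a diffeomorphism, as for $\CP^N$ and for hyperbolic manifolds. The progressions in Theorem~\ref{thm:all} come from the periodicity theorem and are not explicit. We do not know whether all sufficiently large dimensions have the property in the Question.
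\end{rmk}

\subsection{From manifold topology to stable homotopy theory}
Fix an odd prime $p$, and let
\[
F=\operatorname{fib}\bigl(S^0_{(p)}\longrightarrow L_1S^0\bigr)
\]
be the fiber of localization at $p$-local $K$-theory. By Sullivan's splitting of $G/O$, each nonzero class in $F^0(M)$ gives an essential smoothing. The difficulty is to show that a class is nonzero when nothing is known about the attaching maps of $M$.

We use one fact about $M$: at an odd prime, an oriented manifold is orientable for the Brown--Peterson spectrum $BP$. Its top cell therefore splits off in any cohomology theory represented by a $BP$-module. Stable maps from the sphere to a $BP$-module kill all positive stems, so they are of no use here. We need \emph{unstable} operations.

\subsection{Methods for finding nonzero cohomotopy classes}
Let $E$ be Morava $E$-theory of height $h\geq2$, and let $D=\operatorname{fib}(E\to L_{h-1}E)$ be its monochromatic layer.

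\begin{thmx}\label{thm:operation}
There are a nonzero element $\gamma\in\pi_0E$ and an operation
\[
\kappa\colon\widetilde\pi^0(X)\longrightarrow\widetilde D^0(X),\qquad\kappa(0)=0,
\]
natural for pointed maps of finite complexes, with the following property. For each finite $p$-local spectrum $W$ of type $h$ there is an integer $a$ such that, whenever $X$ is a $2a$-fold suspension and $\Sigma^\infty X$ is a shift of $W$, the image of $\kappa(y)$ in $\widetilde E^0(X)$ is $\gamma$ times the image of $y$.
\end{thmx}

The operation is a M\"obius-weighted sum of norms for the group $(\Z/p)^h$. In rank one this sum is the operation in Segal's proof of the Kahn--Priddy theorem \cite{Seg}. The same M\"obius numbers occur in Rezk's formula for the logarithm \cite{Rez}, which suggested the construction. Hurewicz maps for infinite loop spaces with generalized coefficients are studied by Kuhn \cite{Kuh}.

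At height two the space $\Omega^\infty F$ already plays the role of such an operation, with no loss of a factor $\gamma$. This is the source of Theorems~\ref{thm:projective} and~\ref{thm:symplectic}. It replaces the cobar calculation by which \cite{HKX} show that $\beta$-elements survive on the top cell of $\CP^N$. The use of divided $\beta$-elements at all primes, and the counting argument in Section~\ref{sec:density}, follow \cite{HKX}.

\subsection{Organization}
\begin{itemize}
\item Section~\ref{sec:smoothing} recalls the smoothing theory, and Section~\ref{sec:criteria} gives the detection criteria.
\item Section~\ref{sec:heights} proves Theorem~\ref{thm:operation}, Theorem~\ref{thm:all} and Corollary~\ref{cor:runs}.
\item Section~\ref{sec:two} proves Theorem~\ref{thm:projective}, and Section~\ref{sec:density} proves Theorem~\ref{thm:symplectic}.
\end{itemize}
Throughout, manifolds are connected, $p$ is odd and $q=2p-2$. Spectra are localized at $p$, except that $\widetilde\pi^0$ denotes integral stable cohomotopy.

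\section{Concordance classes and stable cohomotopy}\label{sec:smoothing}

By Kirby--Siebenmann \cite{KS}, concordance classes of marked smoothings of $M$ form the finite group $[M,Top/O]$. The normal invariant is induced by the first map in the fiber sequence
\[
Top/O\longrightarrow G/O\longrightarrow G/Top.
\]
If $c\colon M\to S^n$ is the degree-one collapse, then $c^*$ sends $\Sigma\in\Theta_n=\pi_n(Top/O)$ to $M\mathbin\#\Sigma$. We use three classical results.

\begin{theorem}\label{thm:classical}
Localize at an odd prime $p$.
\begin{enumerate}
\item[(i)] \textup{(Sullivan; see \cite{MM}.)} There are splittings of spaces $SG\simeq J\times\Cok J$ and $G/O\simeq BSO\times\Cok J$, in which $\Cok J\to SG\to G/O$ is the inclusion of a factor. The homotopy groups of $J$ are the image of the $J$-homomorphism. Moreover $G/Top\simeq BO$.
\item[(ii)] \textup{(Hodgkin--Snaith \cite{HoSn}.)} The space $\Cok J$ is $K$-acyclic.
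\item[(iii)] \textup{(Bousfield \cite{Bou}, Ravenel \cite{Rav84}.)} The nonzero groups $\pi_kL_1S^0$ are $\Z_{(p)}$ for $k=0$, $\Q/\Z_{(p)}$ for $k=-2$, and $\Z/p^{1+\nu_p(w)}$ for $k=wq-1$ with $w\neq0$. In positive degrees the image of $J$ maps isomorphically onto them.
\end{enumerate}
\end{theorem}

\begin{prop}\label{prop:smoothing}
For finite complexes $X$ there is a natural pointed map $F^0(X)\to[X,Top/O]_{(p)}$ whose composite to $[X,G/O]_{(p)}$ is injective. In particular, if $F^0(M)\neq0$, then $p$ divides $|\oC(M)|$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:classical}(ii), the composite
\[
\Cok J\longrightarrow SG\simeq Q_0S^0\longrightarrow\Omega^\infty L_1S^0
\]
is null. Hence the map to $Q_0S^0$ lifts to a map $\Cok J\to\Omega^\infty F$, which is injective on homotopy groups. By (i) and (iii), the two spaces are connected and their homotopy groups have the same finite orders. So $\Omega^\infty F\simeq\Cok J$, and this space is a retract of $G/O$. Again by (ii), the map $\Cok J\to G/Top\simeq BO$ is null. The inclusion $\Cok J\to G/O$ therefore lifts to $Top/O$.
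\end{proof}

\begin{lemma}\label{lem:rigid}
Suppose that every homotopy self-equivalence of $M$ is homotopic to a diffeomorphism. If $h\colon M'\to M$ is an essential smoothing, then $M'$ is not diffeomorphic to $M$.
\end{lemma}

\begin{proof}
If $\phi\colon M\to M'$ were a diffeomorphism, then $h\phi$ would be homotopic to a diffeomorphism $\psi$. Then $h\simeq\psi\phi^{-1}$ would have zero normal invariant.
\end{proof}

The hypothesis holds for $\CP^N$, whose self-equivalences are homotopic to the identity or to complex conjugation. It holds for closed hyperbolic manifolds by Mostow rigidity \cite{Mos}.

\section{Detection criteria}\label{sec:criteria}

\subsection{Orientations}

\begin{lemma}\label{lem:degree}
Let $R$ be $BP$ or a Morava $E$-theory, and let $A$ be an $R$-module spectrum. If $f\colon M\to M'$ is a map of closed oriented $n$-manifolds whose degree is prime to $p$, then $f^*\colon A^*(M')\to A^*(M)$ is injective.
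\end{lemma}

\begin{proof}
The $p$-local cohomology of $MSO$ is free and even, and $\pi_*R$ is even. So the Thom class lifts to $R^0(MSO)$, and both manifolds are $R$-orientable. The Gysin map satisfies $f_!f^*(u)=f_!(1)\cdot u$. The class $f_!(1)\in R^0(M')$ restricts to $\deg f$ at a point, so it is a unit.
\end{proof}

\subsection{Visible classes}

\begin{defn}
A class in $F^*(X)$ is \emph{visible} if its image in $(BP\wedge F)^*(X)$ is nonzero.
\end{defn}

By Lemma~\ref{lem:degree}, visible classes stay visible under pullback along maps of degree prime to $p$. They are plentiful, because
\[
BP_*F=\Sigma^{-2}BP_*/(p^\infty,v_1^\infty)
\]
by the localization theorem \cite{Rav84}.

Let $\alpha\colon\Sigma^qS^0/p\to S^0/p$ be the Adams map, and let $K_j$ be the cofiber of $\alpha^j$. Since $K_j$ is $K$-acyclic, $F\wedge K_j\simeq K_j$. This gives a cofiber sequence
\begin{equation}\label{eq:cofiber}
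\Sigma^{-jq-1}K_j\longrightarrow F/p\xrightarrow{\ \alpha^j\ }\Sigma^{-jq}F/p.
\end{equation}
Composing with $\Sigma^{-1}F/p\to F$, we obtain
\[
\pi_j\colon\Sigma^{-jq-2}K_j\longrightarrow F.
\]
Multiplication by $p$ is onto on $BP_*F$, and multiplication by $v_1$ is onto on $BP_*(F/p)$. Hence $\pi_j$ is injective on $BP$-homology. Up to a unit, it sends $u\in BP_*/(p,v_1^j)$ to $u/pv_1^j$.

We use two self-maps, both for $p\geq5$. Put $P=p(p^2-1)$.

\begin{theorem}\label{thm:selfmaps}
\textup{(Smith \cite{Smi70}; Oka \cite{Oka}, Smith \cite{Smi77}, Zahler \cite{Zah}.)} For $p\geq5$ there are maps
\[
f_1\colon\Sigma^{2(p^2-1)}K_1\to K_1,\qquad f\colon\Sigma^{2P}K_{p-1}\to K_{p-1},
\]
which induce multiplication by $v_2$ and by $v_2^p$ on $BP$-homology.
\end{theorem}

\section{Detection at all heights}\label{sec:heights}

Fix $h\geq2$ and put $V=(\Z/p)^h$.

\subsection{A M\"obius sum of norms}
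Let $X$ be a pointed finite complex and $y\in\widetilde\pi^0(X)$. For a finite abelian group $Q$, precompose the norm of $y$ \cite{HHR} with the diagonal $X\to X^{\wedge Q}$. This gives a class
\[
P^Q(y)\in\widetilde\pi^0_Q(X)
\]
in genuine equivariant cohomotopy, where $Q$ acts trivially on $X$. It is natural for pointed maps. Its geometric fixed points, with their residual action, are $\Phi^KP^Q(y)=P^{Q/K}(y)$. When $Q$ is a quotient of $V$, we inflate $P^Q(y)$ to $V$ without changing the notation.

Let $\mu$ be the M\"obius function of the lattice of subgroups of $V$, and set
\[
\Theta(y)=\sum_{H\leq V}\mu(0,H)\,P^{V/H}(y)\ \in\ \widetilde\pi^0_V(X).
\]
Recall the tom Dieck splitting
\[
\widetilde\pi^0_V(X)\cong\bigoplus_{K\leq V}[\Sigma^\infty X,\Sigma^\infty B(V/K)_+].
\]
Under it, $\Phi^K$ is the projection onto the summands indexed by subgroups containing $K$.

\begin{lemma}\label{lem:free}
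The class $\Theta(y)$ lies in the summand indexed by $K=0$. It therefore defines a natural class $\theta(y)\in[\Sigma^\infty X,\Sigma^\infty BV_+]$.
\end{lemma}

\begin{proof}
For $K\neq0$ we have
\[
\Phi^K\Theta(y)=\sum_{L\geq K}\Bigl(\sum_{H+K=L}\mu(0,H)\Bigr)P^{V/L}(y).
\]
Each inner sum is zero by Weisner's theorem \cite[\S3.9]{Sta}, applied to the interval $[0,L]$.
\end{proof}

\subsection{A monochromatic class on $BV$}
For a finite abelian $p$-group $Q$, let $e_Q\in E^0(BQ)$ be the Euler class of the reduced complex regular representation, moved to degree zero by periodicity. We use the following results.
\begin{enumerate}
\item The ring $E^0(BQ)$ is local, and it is finite free over $\pi_0E$. Since $V$ is generated by $h$ elements, $e_V$ is not nilpotent \cite{HKR}.
\item The Borel $V$-spectrum associated with $L_{h-1}E$ is nilpotent for the family of subgroups of rank at most $h-1$ \cite{MNN}. Its geometric $V$-fixed points thus vanish, so $e_V$ becomes nilpotent in $(L_{h-1}E)^0(BV)$.
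\item The norm $\Nm\colon E^\vee_0(BV)\to E^0(BV)$ is an isomorphism of $E^0(BV)$-modules \cite{GS,Str}. Here $E^\vee_0$ denotes $K(h)$-localized homology.
\end{enumerate}
Put $[BV]=\Nm^{-1}(1)$.

\begin{lemma}\label{lem:class}
There is a map $\widetilde g\colon\Sigma^\infty BV_+\to D$ whose image $g\in E^0(BV)$ satisfies $\langle g,[BV]\rangle\neq0$.
\end{lemma}

\begin{proof}
By (2), choose $k$ such that $e_V^k$ vanishes in $(L_{h-1}E)^0(BV)$. By (1) and (3), the class $e_V^k\cap[BV]$ is nonzero. The free modules $E^0(BV)$ and $E_0^\vee(BV)$ are dual, so some $u\in E^0(BV)$ satisfies $\langle ue_V^k,[BV]\rangle\neq0$. The class $g=ue_V^k$ vanishes in $(L_{h-1}E)^0(BV)$, and hence lifts to $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operation}]
Define
\[
\kappa(y)=\widetilde g\circ\theta(y),\qquad\gamma=\mu(0,V)\,\langle g,[BV]\rangle.
\]
Since $\mu(0,V)=(-1)^hp^{\binom h2}$ and $\pi_0E$ is torsion-free, $\gamma\neq0$.

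Let $X=S^{2a}\wedge X_0$ be as in the statement, and let $Q$ be a nontrivial quotient of $V$. The diagonal of $X$ factors through $S^{2a\rho}\wedge X_0$, where $\rho$ is the real regular representation of $Q$. The image of $P^Q(y)$ in
\[
\widetilde E^*(X\wedge BQ_+)\cong\widetilde E^*(X)\otimes_{\pi_0E}E^0(BQ)
\]
is therefore divisible by $e_Q^a$. As $W$ has type $h$, this module has finite length in each degree, bounded in terms of $W$ alone. The class $e_Q$ lies in the maximal ideal of $E^0(BQ)$. So the image of $P^Q(y)$ is zero once $a$ is large in terms of $W$.

Only the term $H=V$ remains. Thus $\Theta(y)$ maps to $\mu(0,V)\,y\otimes1$ in $\widetilde E^0(X\wedge BV_+)$. The summand $K=0$ of the tom Dieck splitting maps to Borel cohomology through the norm. By (3), the image of $\theta(y)$ in $\widetilde E^0(X)\otimes E^\vee_0(BV)$ is $\mu(0,V)\,y\otimes[BV]$. Pairing with $g$ gives $\gamma y$.
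\end{proof}

\subsection{Exotic spheres for all oriented manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let the given progression be the residue class $n_0$ modulo $b$. Choose $h\geq2$ with $h\equiv-n_0\pmod b$, and let $\kappa$ and $\gamma$ be as in Theorem~\ref{thm:operation}.

By the periodicity theorem \cite{HS,HSt}, there is a generalized Moore spectrum $W$, built by taking successive cofibers of self-maps, with bottom cell $S^0$ and
\[
BP_*W=BP_*/I,\qquad I=(p^{i_0},v_1^{i_1},\dots,v_{h-1}^{i_{h-1}}).
\]
Replacing each self-map by a power, we arrange that all $i_k$ are divisible by $b$ and are so large that $\gamma\notin I\cdot\pi_*E$. The top cell of $W$ has dimension
\[
d=h+\sum_{k=1}^{h-1}i_k(2p^k-2)\equiv h\pmod b.
\]
Choose a self-map $v\colon\Sigma^\lambda W\to W$ that induces multiplication by a power of $v_h$, with $\lambda>0$ divisible by $b$. For $t$ large, put $n=t\lambda-d$, so that $n\equiv n_0\pmod b$. Consider the composites
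\[
y\colon\Sigma^nW\xrightarrow{\ v^t\ }\Sigma^{-d}W\longrightarrow S^0,
\qquad
x\colon S^n\longrightarrow\Sigma^nW\xrightarrow{\ y\ }S^0,
\]
where the unlabelled maps are the projection to the top cell and the inclusion of the bottom cell.

For $t$ large, $\Sigma^nW$ is the suspension spectrum of a $2a$-fold suspension $X$, and the bottom cell is included by a map of spaces $\iota\colon S^n\to X$. The cofiber sequences defining $W$ show that $E^*(W)\cong\pi_*E/I$, generated by the top cell. The map $v$ acts invertibly on this module, so $y$ is also a generator. Since $\gamma\notin I$, Theorem~\ref{thm:operation} gives $\kappa(y)\neq0$.

The module
\[
\pi_*D=\Sigma^{-h}\pi_*E/(p^\infty,v_1^\infty,\dots,v_{h-1}^\infty)
\]
is injective over $\pi_*E$. Therefore $\widetilde D^*(X)=\operatorname{Hom}_{\pi_*E}(\widetilde E_*X,\pi_*D)$. The map $\iota$ is onto in $E$-homology, so $\iota^*$ is injective in $D$-cohomology. Hence
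\[
\kappa(x)=\iota^*\kappa(y)\neq0.
\]

Now let $M$ be any closed oriented $n$-manifold, with collapse $c\colon M\to S^n$. Naturality and Lemma~\ref{lem:degree} give
\[
\kappa(c^*x)=c^*\kappa(x)\neq0.
\]
So $c^*x$ is a nonzero $p$-power torsion class. Since $h\geq2$, the spectrum $W$ is $K$-acyclic, and $x$ lifts to a class $\widetilde x\in\pi_nF$. Then $c^*\widetilde x\neq0$ in $F^0(M)$. Let $\Sigma\in(\Theta_n)_{(p)}$ be the image of $\widetilde x$ under Proposition~\ref{prop:smoothing}. It does not depend on $M$. By the naturality and injectivity in that proposition, $M\mathbin\#\Sigma$ has nonzero normal invariant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:runs}]
Choose distinct odd primes whose product is at least $r$. Start with any progression $\mathcal P$. For each chosen prime $p$ and each $0\leq i\leq L$ in turn, apply Theorem~\ref{thm:all} to $\mathcal P+i$ and shrink $\mathcal P$ accordingly. For $n$ in the resulting progression and $n\leq\dim M\leq n+L$, every chosen prime divides $|\oC(M)|$. The last assertion follows from Lemma~\ref{lem:rigid}.
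\end{proof}

\section{Computations at height two}\label{sec:two}

In this section $p\geq5$.

\subsection{Varieties of small degree}
We first record some homotopy groups of $F$. In degrees at most $(p^2-p)q$, Toda's calculation shows that the cokernel of $J$ has as a basis the products $\alpha_1^\epsilon\beta_1^k\beta_s$ in that range, with $\epsilon\in\{0,1\}$ and $|\beta_s|=(s(p+1)-1)q-2$; see \cite[\S4.4]{Rav04}. Together with Theorem~\ref{thm:classical}(iii), this gives the following for $w<p^2-p$, where $s\geq1$:
\begin{equation}\label{eq:toda}
\begin{aligned}
\pi_{wq-1}F&=0,\\
\pi_{wq-2}F&=\begin{cases}\Z/p^{1+\nu_p(w)},&w<0,\\ \Z/p\{\beta_s\},&w=s(p+1)-1,\\0,&\text{otherwise},\end{cases}\\
\pi_{wq-3}F&=\begin{cases}\Q/\Z_{(p)},&w=0,\\ \Z/p\{\alpha_1\beta_s\},&w=s(p+1),\\0,&\text{otherwise}.\end{cases}
\end{aligned}
\end{equation}
The group $\pi_{-q-2}F=\Z/p$ is generated by the restriction of $\pi_1$ to the bottom cell. This generator is visible.

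\begin{prop}\label{prop:cp}
Let $t\geq1$ and $m=tP-p$. If $m\leq N\leq m+(p-1)^3$, then $F^0(\CP^N)$ contains a visible class.
\end{prop}

\begin{proof}
Put $\ell=(p-1)^2$ and $N'=m+(p-1)^3$. The spectrum $\CP^{N'}/\CP^{m-1}$ splits $p$-locally according to the dimension of cells modulo $q$ \cite{MNT}. Let $\Sigma^{2m}Y$ be the summand containing the bottom cell. Then $Y$ has one cell in dimension $iq$ for each $0\leq i\leq\ell$, which we call cell $i$. We have
\[
\mathcal P^1x^{m+i(p-1)}=-i\,x^{m+(i+1)(p-1)}
\]
for the Steenrod power $\mathcal P^1$. So cell $i+1$ is attached to cell $i$ by a unit multiple of $\alpha_1$ exactly when $p\nmid i$.

\emph{Step 1: restriction to cell $0$ is an isomorphism $[Y,\Sigma^{q+2}F]\cong\Z/p$.} In the Atiyah--Hirzebruch spectral sequence, cell $i$ contributes $\pi_{(i-1)q-2}F$ to this group, and differentials on these classes land in $\pi_{(i-1)q-3}F$. By \eqref{eq:toda}, the contributions are $\Z/p$ on cell $0$ and $\beta_s$ on cell $s(p+1)$. The possible targets are $\Q/\Z_{(p)}$ on cell $1$ and $\alpha_1\beta_s$ on cell $s(p+1)+1$.

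Here $1\leq s<p$, so $p\nmid s(p+1)$. Also $\ell\equiv4\pmod{p+1}$, so cell $s(p+1)$ is never the top cell. Hence each $\beta_s$ hits the corresponding $\alpha_1\beta_s$ by the first differential. The class on cell $0$ does not hit cell $1$, because these two cells form a wedge. It therefore survives, and it is the only survivor.

A generator has order $p$, so it lifts to a map $\xi\colon Y\to\Sigma^{q+1}F/p$.

\emph{Step 2: $\alpha^{p-1}\xi=0$.} The map $\alpha^k\xi$ lies in a group to which cell $i$ contributes $\pi_{wq-1}(F/p)$, with $w=i+k-1$. For $1\leq k\leq p-1$ we have
\[
0\leq w\leq\ell+p-2<p^2-p.
\]
By \eqref{eq:toda}, this contribution vanishes unless $w=s(p+1)-1$ for some $s$.

We claim that $\alpha^k\xi$ is null on the skeleton formed by the cells $i<kp$. For $k=1$, these cells have $0\leq w\leq p-1$ and contribute nothing. Suppose the claim holds for some $k\leq p-2$. Then $\alpha^{k+1}\xi$ factors through the quotient formed by the cells $i\geq kp$. For this map, the cells with $kp\leq i<(k+1)p$ have
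\[
k(p+1)\leq w\leq(k+1)(p+1)-2,
\]
so they too contribute nothing. This proves the claim. Since $\ell<(p-1)p$, we obtain $\alpha^{p-1}\xi=0$.

\emph{Step 3: periodization.} By \eqref{eq:cofiber}, $\xi$ lifts to a map $u\colon\Sigma^{(p-2)q}Y\to K_{p-1}$. The generator of $\pi_{-q-2}F$ is visible, so on cell $0$ the $BP$-Hurewicz image of $u$ is a unit multiple of $v_1^{p-2}$. The composite
\[
\pi_{p-1}\circ f^t\circ u\colon\Sigma^{2m}Y\longrightarrow F
\]
then has Hurewicz image a unit multiple of $v_2^{tp}/pv_1\neq0$ on the bottom cell.

Pull this class back to $\CP^{N'}$. Its restriction to $\CP^m$ is the pullback of a visible class along $\CP^m\to S^{2m}$, and is visible by Lemma~\ref{lem:degree}. Its restriction to each intermediate $\CP^N$ is therefore visible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}(i)]
Put $\delta=\langle x^N,[M]\rangle$. The class $x$ is induced by a map $M\to\CP^N$ of degree $\delta$. By the prime number theorem, the product of the primes $p$ with $p^3\leq N\leq\frac32p^3$ is
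\[
\exp\bigl((1-(2/3)^{1/3}+o(1))N^{1/3}\bigr).
\]
Since $1-(2/3)^{1/3}>1/8$, for large $N$ one of these primes does not divide $\delta$, and it is at least $7$. For this prime,
\[
0\leq N-(P-p)\leq\tfrac12p^3+2p\leq(p-1)^3.
\]
Proposition~\ref{prop:cp}, with $t=1$, gives a visible class on $\CP^N$. Its pullback to $M$ is visible by Lemma~\ref{lem:degree}. Now apply Proposition~\ref{prop:smoothing}.
\end{proof}

\subsection{Growth of Betti numbers}
Write $b_i$ for the Betti numbers of $M$, with $b_i=0$ for $i<0$.

\begin{theorem}\label{thm:betti}
Let $M$ be a closed oriented $2N$-manifold with no $p$-torsion in its homology, where $N\geq p^2-p-1$. Let $k\in[0,p^2-2]$ be the residue of $N+p$ modulo $p^2-1$. Suppose that $b_i=0$ for odd $i<2k$, and that
\[
b_{2k}>b_{2k-q}+b_{2k-pq}+b_{2k-(2p^2-4)}.
\]
Then $p$ divides $|\oC(M)|$.
\end{theorem}

\begin{proof}
Write $m=N-k=s(p^2-1)-p$, with $s\geq1$. In odd degrees $i\leq2p^2-5$, the group $\pi_iK_1$ vanishes except for $i=q-1$, $pq-1$ and $2p^2-5$, where it has order at most $p$. This follows from Toda's calculation and the two cofiber sequences defining $K_1$.

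Consider the Atiyah--Hirzebruch spectral sequence for $K_1^*(M)$. The group $H^{2m}(M;\pi_0K_1)$ has order $p^{b_{2k}}$ by Poincar\'e duality. Differentials on it land in subquotients of the groups $H^{2m+i+1}(M;\pi_iK_1)$ with $0<i<2k$. These vanish for even $i$. By hypothesis, the product of their orders for odd $i$ is less than $p^{b_{2k}}$. So some nonzero $z\in H^{2m}(M;\F_p)$ is a permanent cycle. Choose a map $u\colon\Sigma^\infty_+M\to\Sigma^{2m}K_1$ representing it.

The class $\pi_1\circ f_1^s\circ u$ lies in $F^0(M)$. Its image in $(BP\wedge F)^0(M)$ has leading term a unit multiple of $z\otimes v_2^s/pv_1$. As $M$ has no $p$-torsion, $BP^*(M)$ is free and the spectral sequence for $(BP\wedge F)^*(M)$ collapses. The class is therefore visible, and Proposition~\ref{prop:smoothing} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projective}(ii)]
Let $M$ be the Grassmannian of $r$-planes in $\mathbb C^{r+r'}$, with $r\leq r'$ and $N=rr'$. The case $r=1$ is covered by part (i). Assume $N\geq625$, so that $r'\geq25$. For $k\leq25$, the number $b_{2k}$ is then the coefficient of $T^k$ in
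\[
G_r(T)=\prod_{i=1}^r(1-T^i)^{-1}.
\]
At $p=5$, Theorem~\ref{thm:betti} requires the coefficient of $T^k$ in $(1-T^4-T^{20}-T^{23})G_r(T)$ to be positive, for one $k\leq23$.

For $r=3$ we have $b_{2k}>b_{2k-8}$ for all $k\leq23$. For $20\leq k\leq23$ the difference is at least $14$, while the two remaining terms add up to at most $4$. So all coefficients through $T^{23}$ are positive. Multiplying by further factors $(1-T^i)^{-1}$ preserves this, which settles $r\geq3$.

For $r=2$ we have $b_{2k}=\lfloor k/2\rfloor+1$, and the inequality at $p=5$ holds unless $k=22$ or $23$. In those two cases the residue of $N+7$ modulo $48$ lies in $\{0,1,24,25\}$. The inequality at $p=7$ then reads $b_{2k}>b_{2k-12}$, and it holds.
\end{proof}

\section{Density one}\label{sec:density}

\subsection{Construction at a fixed prime}
For $p\geq5$, let $B_p$ be the set of positive integers $N$ such that
\[
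tP-(p-1)^2\leq N+1\leq tP-1\qquad\text{for some }t\geq1.
\]

\begin{prop}\label{prop:window}
Let $N\in B_p$, and let $M$ be a closed symplectic $2N$-manifold with no $p$-torsion in its homology. Then $p$ divides $|\oC(M)|$.
\end{prop}

\begin{proof}
There is an integer $j$ with $1\leq j\leq p-1$ such that $m=tP-j(p-1)-1$ satisfies $m\leq N\leq m+p-2$. The image of $\alpha^{p-1-j}$ in $\pi_*K_{p-1}$ has Hurewicz image $v_1^{p-1-j}$. Applying $\pi_{p-1}\circ f^t$ to it gives a class $\beta\in\pi_{2m}F$ whose Hurewicz image is a unit multiple of $v_2^{tp}/pv_1^j$. This is nonzero.

The $m$th power of the symplectic class is nonzero. So $H^{2m}(M;\Z_{(p)})$ is a nonzero free module; let $z$ be a member of a basis. The sphere has no $p$-torsion in stems below $2p-3$, and $2N<2m+2p-2$. Hence $z$ is induced by a stable map $u\colon\Sigma^\infty_+M\to S^{2m}$. Since $M$ has no $p$-torsion, $u$ is part of a basis of the free module $BP^*(M)$. It follows that $\beta\circ u$ is visible, and Proposition~\ref{prop:smoothing} applies.
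\end{proof}

\subsection{Density one counting}
We write $d$ for natural density. The next lemma is a version of the count in \cite[\S9]{HKX}.

\begin{lemma}\label{lem:count}
For all $p_0\geq5$ and $\epsilon>0$, there is a finite set of primes $p\geq p_0$ such that the union of the corresponding sets $B_p$ has density greater than $1-\epsilon$.
\end{lemma}

\begin{proof}
The set $B_p$ consists of the $N$ for which the residue of $-N-1$ modulo $P$ lies in $[1,(p-1)^2]$. Let $U_p$ be the complement of the union of the $B_{p'}$ with $p_0\leq p'<p$. It has a period $L$ that is prime to $p$, and we may assume that $p^2-1$ divides $L$.

Consider a residue class modulo $L$ on which the residue of $-N-1$ modulo $p^2-1$ lies in $[1,(p-1)^2]$. Such classes make up a proportion $1-2/(p+1)$ of all classes. Each of them splits into $p$ classes modulo $pL$, and exactly one of these lies in $B_p$. Therefore
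\[
d(U_p\cap B_p)\geq\frac1p\Bigl(d(U_p)-\frac2{p+1}\Bigr).
\]
The sets $U_p\cap B_p$ are disjoint, so the sum of their densities is at most one. The densities $d(U_p)$ decrease. Since $\sum1/p$ diverges and $\sum1/p^2$ converges, they must tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symplectic}]
Let $\mathcal D$ be the set of integers lying in $B_p$ for at least $r$ primes $p$. Given $\epsilon>0$, Lemma~\ref{lem:count} provides $r$ disjoint finite sets of primes, each covering a set of density greater than $1-\epsilon$. So $\mathcal D$ has lower density at least $1-r\epsilon$, and hence $d(\mathcal D)=1$. If $N\in\mathcal D$, Proposition~\ref{prop:window} shows that at least $r$ distinct primes divide $|\oC(M)|$.
\end{proof}

\end{document}
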